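\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title[Einstein relation in a one-dimensional ideal gas]{Ballistic motion and Einstein relation for a particle driven through a one-dimensional ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

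\begin{document}

\begin{abstract}
We consider a tracer of mass $M$ pulled by a constant force through an infinite one-dimensional ideal gas of unit-mass particles, initially in thermal equilibrium. The dynamics is Newtonian, there is no thermostat and all recollisions are retained. For every mass and every positive force we prove that the time-averaged velocity of the tracer is asymptotically bounded away from zero and from infinity. For weak forces we bound it above and below by linear functions of the force, whose slopes are one half of the classical bounds on the equilibrium variance. We then take $M=1$ and prove the Einstein relation, with time sent to infinity first: almost surely, every limit point of the time-averaged velocity equals $\beta DF+O(F^{21/20})$, where $F$ is the force, $\beta$ the inverse temperature and $D$ the equilibrium diffusion constant. We also compute the linear response of the gas. The equal-mass results apply to a charged rod in a fluid of hard rods.
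\end{abstract}

\maketitle

\section{Introduction}

A particle which collides elastically with the atoms of an ideal gas is one of the basic mechanical models of Brownian motion. When a constant force $F$ acts on the particle, the gas is expected to carry away the work done by the force and to produce a finite drift. The Einstein relation predicts that for small $F$ this drift is $\beta DF+o(F)$, where $\beta$ is the inverse temperature and the variance of the unforced particle at time $t$ is asymptotic to $2Dt$ (see \cite{FGL} for a general discussion). We study this problem on the line, for the infinite Hamiltonian system. Randomness enters only through the initial condition.

The unforced system has a long history. When the tracer has the same mass as the atoms, its motion is asymptotically Brownian and $D$ is explicit \cite{H,Je,LP,Sp}. For an arbitrary mass, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST} obtained upper and lower diffusive bounds which do not depend on the mass (see also the survey in \cite{BTT}). For the forced system, Boldrighini, Cosimi and Frigio \cite{BCF} found numerical evidence for the Einstein relation, both for equal and for different masses. The main obstacle to a proof is given by recollisions. An atom whose velocity is close to the drift can meet the tracer again after an arbitrarily long time, and in the presence of the force even the equal-mass dynamics is no longer a relabelling of free motion.

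The closest rigorous results concern models in which this memory is limited. Boldrighini and Soloveitchik \cite{BS1,BS2} proved existence of the drift and the Einstein relation for a rod in a planar gas, whose atoms move transversally out of the strip swept by the rod. On the line, steady states have been constructed when the atoms are initially at rest \cite{BCFN} or have finite lifetimes \cite{PSV}. We also mention \cite{CELS} for the thermostatted periodic Lorentz gas, and \cite{GMP,LR,Lo} for stochastic dynamics. To our knowledge, for the one-dimensional gas at positive temperature with all recollisions, neither the Einstein relation nor the positivity of the speed had been proved for any value of the mass.

Let us describe our results. We call $v_-$ and $v_+$ the lower and the upper limit of $X_t/t$ as $t\to\infty$, where $X_t$ is the position of the tracer. In Theorem \ref{th:ohm} we show that $0<v_-\le v_+<\infty$ for every mass and every $F>0$. We also show that, as $F\downarrow0$, the ratios $v_\pm/F$ are confined to the interval which the Einstein relation would predict from the bounds of \cite{SS,ST}. Our main result, Theorem \ref{th:einstein}, states that for equal masses both $v_-/F$ and $v_+/F$ converge to $\beta D$, at a polynomial rate. As in the work of Loulakis on the exclusion process \cite{Lo}, the relation is thus established for all limit points of the velocity. We do not prove that $v_-=v_+$ at fixed $F$. Finally, Theorem \ref{th:wake} gives to first order in $F$ the wake which the tracer creates in the gas.

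The proofs use no mixing property of the forced dynamics. They start from a change of measure (Proposition \ref{prop:change}), which is an infinite-volume form of the work relation of Bochkov and Kuzovlev \cite{BK} and Jarzynski \cite{Ja}, and which takes the place of the Girsanov formula in \cite{LR}. It shows that the large deviation cost of the state of the gas at time $t$ is at most the work $\beta FX_t$. We test this bound against conserved quantities. The use of particle and momentum balance goes back to the equilibrium analysis in \cite{SS}, and the comparison of a current with the dissipation is in the spirit of thermodynamic uncertainty relations \cite{BaS}. The sharp constant requires, in addition, a local equilibrium estimate for the velocity of the tracer which holds over an infinite time horizon. We obtain it by counting the atoms which cross the Lipschitz envelopes of the trajectory.

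\medskip

\noindent
{\bf Outline of the paper}: Section \ref{sec:model} contains the definition of the model and the change of measure. The main results are stated in Section \ref{sec:results} and applied to hard rods in Section \ref{sec:rods}. Section \ref{sec:poisson} recalls the facts on Poisson processes that we need. The proofs are given in Sections \ref{sec:basic}--\ref{sec:wake}, and Appendix \ref{app} deals with the dynamics of finitely many particles.

\section{A driven tracer in an ideal gas}\label{sec:model}

\subsection{Dynamics and initial distribution}
We choose units in which the mass of the atoms, the density of the gas and the inverse temperature are equal to one. We set
\[
\kappa:=\frac1{\sqrt{2\pi}},\qquad h(v):=\kappa e^{-v^2/2},\qquad H(r):=\int_r^\infty h(v)\,dv ,
\]
and note that $\int|v|h(v)dv=2\kappa$ and $\int|v|^3h(v)dv=4\kappa$.

The tracer has mass $M>0$, position $X_t$ and velocity $V_t$. Between collisions it has acceleration $F/M$, with $F>0$, while the atoms move freely and do not interact with each other. When the tracer, with velocity $V$, meets an atom with velocity $v$, the two velocities become
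\[
V'=V+\frac{2}{M+1}(v-V),\qquad v'=v+\frac{2M}{M+1}(V-v).
\]
In particular each atom remains on the same side of the tracer forever. Velocities are taken right-continuous in time.

We identify $z=(x,v)\in\bbR^2$ with the space-time \emph{line} $z(s)=x+vs$, and we set
\[
\nu(dz):=h(v)\,dx\,dv .
\]
For each $s$, this measure is invariant under $(x,v)\mapsto(z(s),v)$. An atom which at time $t$ has position $q$ and velocity $v$ is represented by its \emph{line at time $t$}, namely $(q-vt,v)$. We write $\Pi_t$ for the collection of these lines, viewed also as a counting measure. Given a measure $\mu$ on $\bbR^2$, we use the notation $\mu(f)=\int f\,d\mu$ and $\mu(f;U)=\int_Uf\,d\mu$.

The initial data $\Pi_0$, $V_0$, $X_0$ are independent. The configuration $\Pi_0$ is a Poisson process with intensity $\nu$, the velocity $V_0$ is centered Gaussian with variance $1/M$, and $X_0$ is uniform on $[0,1]$. The last choice is made for convenience: by translation invariance the law of $(X_t-X_0)_{t\ge0}$ is the same as for $X_0=0$.

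\subsection{Non-explosion}
For finitely many atoms we use the following classical fact, whose proof is recalled in Appendix \ref{app}.

\begin{Lemma}\label{lem:finite}
Consider the tracer together with $N<\infty$ atoms. Outside a Lebesgue null set of initial data the motion is defined for all times, and each bounded time interval contains finitely many collisions, each involving one atom and having non-zero relative velocity. The time-$t$ map is injective and preserves Lebesgue measure. During $[0,t]$ the total momentum increases by $Ft$ and the total kinetic energy increases by $F(X_t-X_0)$.
\end{Lemma}

We introduce the graph $\Gamma_t:=\{(s,X_s):0\le s\le t\}$ and the set of lines
\[
\Lambda(t,R):=\{z:\ |z(s)|\le R\text{ for some }s\in[0,t]\}.
\]
If $f$ depends only on the velocity, then
\begin{equation}\label{eq:box}
\nu\big(f;\Lambda(t,R)\big)=\int(2R+t|v|)f(v)h(v)\,dv .
\end{equation}
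Given an integer $R\ge2$, we run the finite system made of the tracer and of the atoms in $\Lambda(R,R)$ up to the time $\zeta_R:=R\wedge\inf\{t:|X_t|=R\}$. The other atoms cannot meet the tracer before $\zeta_R$. These motions are therefore consistent as $R$ grows, and they define the infinite dynamics up to time $\sup_R\zeta_R$.

\begin{Lemma}\label{lem:apriori}
Let $A:=3\sqrt{F+3}$. There is an integrable random variable $K$ such that a.s.\ $\sup_R\zeta_R=\infty$ and, for all $t\ge0$,
\begin{equation}\label{eq:apriori}
|X_t|<K+At,\qquad \tfrac12MV_t^2\le(F+3)(K+At).
\end{equation}
\end{Lemma}

The next observation will be used many times.

\begin{Remark}\label{rem:lines}
If an atom collides during $[0,t]$, then its line at time $0$ passes through its first collision point, and its line at time $t$ passes through its last collision point in $[0,t]$. Hence both lines meet $\Gamma_t$. In particular, suppose that $\sup_{s\le t}|X_s|\le R$. Then $\Pi_t$ and $\Pi_0$ agree outside $\Lambda(t,R)$. Their restrictions to $\Lambda(t,R)$ describe the same finite set of atoms, which together with the tracer evolves as in Lemma \ref{lem:finite}.
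\end{Remark}

\subsection{Change of measure}
The law of the system at time $t$ can be compared with equilibrium as follows.

\begin{Proposition}\label{prop:change}
For every $t\ge0$ and every measurable function $\Phi\ge0$,
\begin{equation}\label{eq:change}
\bbE\big[e^{-F(X_t-X_0)}\Phi(X_t,V_t,\Pi_t)\big]\le\int_\bbR\bbE\big[\Phi(y,V_0,\Pi_0)\big]\,dy .
\end{equation}
\end{Proposition}

In particular, a collision at a given deterministic time has probability zero. Lemma \ref{lem:apriori} and Proposition \ref{prop:change} are proved in Section \ref{sec:basic}.

\section{Linear response of the tracer and of the gas}\label{sec:results}

From now on $C$ denotes an absolute constant, whose value may vary between occurrences. We set
\[
v_-:=\liminf_{t\to\infty}\frac{X_t}t,\qquad v_+:=\limsup_{t\to\infty}\frac{X_t}t .
\]

\subsection{Tracer of arbitrary mass}

\begin{Theorem}\label{th:ohm}
Let $M>0$.
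\begin{itemize}
\item[(1)] For every $F>0$ there is $c(F)>0$, not depending on $M$, such that a.s.
\[
c(F)\le v_-\le v_+\le3\sqrt{F+3}.
\]
\item[(2)] For every $F\in(0,1/2]$, a.s.
\begin{equation}\label{eq:ohm}
\frac\pi4\,\kappa F-CF^2\le v_-\le v_+\le\frac{\kappa F}{1-F}.
\end{equation}
\end{itemize}
\end{Theorem}

The proof is in Section \ref{sec:ohm}. For $F=0$, the lower and upper bounds of \cite{SS,ST} on the asymptotic variance per unit time are $\sqrt{\pi/8}$ and $\sqrt{2/\pi}$. The slopes $\pi\kappa/4$ and $\kappa$ in \eqref{eq:ohm} are exactly one half of these numbers.

\subsection{Einstein relation for equal masses}
For $M=1$ and $F=0$ the variance of $X_t$ is asymptotic to $t\int|v|h(v)dv$ \cite{Je,Sp}. Hence $D=\kappa$ in our units.

\begin{Theorem}\label{th:einstein}
Let $M=1$. There is $F_0>0$ such that, for every $F\in(0,F_0]$, a.s.
\begin{equation}\label{eq:einstein}
D-CF^{1/20}\le\frac{v_-}F\le\frac{v_+}F\le D+CF,\qquad D=\frac1{\sqrt{2\pi}} .
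\end{equation}
Moreover
\begin{equation}\label{eq:mean}
\lim_{F\downarrow0}\ \limsup_{t\to\infty}\ \bbE\Big|\frac{X_t}{Ft}-D\Big|=0 .
\end{equation}
\end{Theorem}

The proof occupies Sections \ref{sec:einstein}--\ref{sec:velocity}.

\begin{Remark}
The limit $t\to\infty$ is taken at fixed $F$. Thus the statement is not restricted to times of order $F^{-2}$, which is the regime considered in \cite{LR}. We have not tried to optimize the exponent $1/20$. The equality $v_-=v_+$ and the exact value of the mobility for $M\ne1$ are not settled here.
\end{Remark}

\subsection{Response of the gas}
Let $q_i(t)$ and $v_i(t)$ be the position and the velocity of the $i$-th atom.

\begin{Theorem}\label{th:wake}
Let $M=1$ and $F\in(0,F_0]$. Let $g:\bbR^2\to[-1,1]$ be measurable, with $g(y,v)=0$ for $y$ outside a bounded set. For integer $n$ define
\[
G_n:=\sum_ig\Big(\frac{q_i(n)}n,v_i(n)\Big)-n\iint g(y,v)h(v)\,dy\,dv .
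\]
Then a.s.
\[
\limsup_{n\to\infty}\Big|\frac{G_n}{Fn}-\int_\bbR h(v)\Big(\int_0^vg(y,v)\,dy\Big)dv\Big|\le CF^{1/40}.
\]
\end{Theorem}

The inner integral is oriented. To first order in $F$, the phase space density is therefore multiplied by $1+F$ in the region $0<q<vt$ and by $1-F$ in the region $vt<q<0$, and it is unchanged elsewhere. The theorem is proved in Section \ref{sec:wake}.

\section{An example: the hard rod fluid}\label{sec:rods}

Consider the equilibrium fluid of identical hard rods with mass $m$, length $r_0\ge0$, inverse temperature $\beta$ and density $\rho$, where $\rho r_0<1$. Seen from a tagged rod, the gaps between consecutive rods are independent exponential variables with parameter $\bar\rho:=\rho/(1-\rho r_0)$. We apply a constant force $f>0$ to the tagged rod.

Label the rods in increasing order, giving label $0$ to the tagged one, and subtract $jr_0$ from the position of rod $j$. This yields point particles with density $\bar\rho$ and does not change the trajectory of the tagged rod. Collisions between untagged particles only exchange their labels. We thus recover the model of Section \ref{sec:model} with $M=1$, in which the unit of length is $1/\bar\rho$, the unit of velocity is $(\beta m)^{-1/2}$ and $F=\beta f/\bar\rho$. By Theorem \ref{th:einstein}, almost surely every limit point of the time-averaged velocity of the tagged rod equals
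\[
\beta D_{\rm rod}\,f\,\Big(1+O\big((\beta f/\bar\rho)^{1/20}\big)\Big),\qquad D_{\rm rod}=\frac{1-\rho r_0}{\rho\sqrt{2\pi\beta m}} .
\]
The constant $D_{\rm rod}$ is the self-diffusion constant of the hard rod fluid \cite{LP}.

\section{Background on Poisson processes}\label{sec:poisson}

We refer to \cite{LaP} for the following facts. If $\psi$ and $e^\psi-1$ are $\nu$-integrable, then
\begin{equation}\label{eq:laplace}
\bbE\big[\exp\{\Pi_0(\psi)-\nu(e^\psi-1)\}\big]=1 .
\end{equation}
Bernstein's inequality for Poisson variables gives
\begin{equation}\label{eq:bernstein}
\bbP\big(|\Pi_0(U)-\nu(U)|>\lambda n\big)\le2e^{-\lambda^2n/5}\qquad\text{if }\nu(U)\le2n,\quad0<\lambda\le1 .
\end{equation}
The fourth centered moment of $\Pi_0(f)$ is $\nu(f^4)+3\nu(f^2)^2$. Hence, by the Borel--Cantelli lemma, for deterministic integrable functions $f_n$ we have
\begin{equation}\label{eq:lln}
\nu(f_n^2+f_n^4)=O(n)\quad\Longrightarrow\quad\Pi_0(f_n)=\nu(f_n)+o(n)\ \text{ a.s.}
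\end{equation}
Finally, the Mecke formula states that for measurable $f\ge0$
\begin{equation}\label{eq:mecke}
\bbE\Big[\sum_{z\in\Pi_0}f\big(z,X_0,V_0,\Pi_0\setminus\{z\}\big)\Big]=\int\bbE\big[f(z,X_0,V_0,\Pi_0)\big]\,\nu(dz).
\end{equation}
One consequence is that, a.s., the dynamics remains well defined when any one atom is removed.

In the rest of the paper $n$ is a positive integer. The symbols $o(\cdot)$ and $O(\cdot)$ applied to functions of $n$ refer to $n\to\infty$ with all other parameters fixed, and they may be random.

\section{Proof of Lemma \ref{lem:apriori} and Proposition \ref{prop:change}}\label{sec:basic}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
For $R\ge2$ let $B^\pm_R:=\{(x,v):1<\pm x<R/2,\ |v|\le1\}$. We have
\[
\nu\big(v^2/2;\Lambda(R,R)\big)=(1+2\kappa)R<1.8R,\qquad\nu(B_R^\pm)\ge0.34R-1 .
\]
We apply the Chernoff bounds given by \eqref{eq:laplace} at integer $R$, and use that these sets increase with $R$. This gives a random variable $K_0$ with an exponential tail such that
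\[
\Pi_0\big(v^2/2;\Lambda(R,R)\big)\le2R,\qquad\Pi_0(B^\pm_R)\ge R/3\qquad\text{for all real }R\ge K_0 .
\]
Set $K:=\max\{K_0,\,2,\,F+MV_0^2/2\}$.

Let $t<\sup_R\zeta_R$ be such that $|X_s|<K+As$ for all $s<t$, and put $R:=K+At$. Since $A>2$ we have $t<R/2$. Thus only atoms in $\Lambda(R,R)$ can collide during $[0,t]$. Throughout $[0,t]$, the total kinetic energy of these atoms and of the tracer is at most
\begin{equation}\label{eq:energy}
\tfrac12MV_0^2+2R+F(R+1)\le(F+3)R .
\end{equation}

Suppose that $X_t=R$. An atom with initial line $z\in B_R^+$ lies to the right of the tracer, and $z(t)<R$. Hence it has collided before time $t$. Let $u<t$ be the last time at which this happened. Its velocity on $(u,t)$ is at least $(R-X_u)/(t-u)\ge A$. Just before time $t$ these atoms therefore have kinetic energy at least $RA^2/6=\frac32(F+3)R$, which contradicts \eqref{eq:energy}. The case $X_t=-R$ is excluded in the same way using $B_R^-$.

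It follows that $|X_t|<K+At$ for all $t<\sup_R\zeta_R$, and this forces $\sup_R\zeta_R=\infty$. The bound on $V_t$ is contained in \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:change}]
Fix $R>1$ and set $\Lambda:=\Lambda(t,R)$. By monotone convergence it is enough to bound the expectation on the event $E_R:=\{\sup_{s\le t}|X_s|<R\}$. This event depends only on the finite system made of the tracer and of the atoms in $\Lambda$. We condition on $\Pi_0$ outside $\Lambda$, where $\Pi_t=\Pi_0$ on $E_R$.

On $\{\Pi_0(\Lambda)=N\}$, the initial data $(X_0,V_0,z_1,\dots,z_N)$ have density
\[
c_N\,e^{-\cK}\quad\text{on }[0,1]\times\bbR\times\Lambda^N,\qquad c_N:=\frac{e^{-\nu(\Lambda)}\sqrt M\,\kappa^{N+1}}{N!},
\]
where $\cK$ is the total kinetic energy. Let $S$ map the initial data to $X_t$, $V_t$ and the $N$ lines at time $t$. By Lemma \ref{lem:finite}, and since $(q,v)\mapsto(q-vt,v)$ has Jacobian one, $S$ is injective and preserves Lebesgue measure. Moreover
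\[
e^{-\cK}\,e^{-F(X_t-X_0)}=e^{-\cK\circ S}.
\]
By Remark \ref{rem:lines}, $S$ maps the data in $E_R$ into $\bbR\times\bbR\times\Lambda^N$. We change variables by $S$ and enlarge the domain of integration to this last set. Summing over $N$ and averaging over the lines outside $\Lambda$, we obtain the right-hand side of \eqref{eq:change}.
\end{proof}

We will mostly use the proposition through the following consequence.

\begin{Corollary}\label{cor:work}
Let $\psi_{n,y}(z)$ be deterministic and measurable in $(y,z)$, with $\psi_{n,y}$ and $e^{\psi_{n,y}}-1$ integrable with respect to $\nu$. Then a.s.
\begin{equation}\label{eq:work}
\Pi_n(\psi_{n,X_n})+\tfrac14MV_n^2\le\nu\big(e^{\psi_{n,X_n}}-1\big)+FX_n+O(\log n).
\end{equation}
\end{Corollary}

\begin{proof}
Take $t=n$ and
\[
\Phi(y,V,\Pi):=\frac1{1+y^2}\exp\big\{\Pi(\psi_{n,y})-\nu(e^{\psi_{n,y}}-1)+\tfrac14MV^2\big\}.
\]
By \eqref{eq:laplace}, the right-hand side of \eqref{eq:change} equals $\pi\sqrt2$. By Markov's inequality and the Borel--Cantelli lemma, $e^{-F(X_n-X_0)}\Phi(X_n,V_n,\Pi_n)\le n^2$ for all large $n$. We take logarithms and recall that $X_n=O(n)$.
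\end{proof}

\section{Proof of Theorem \ref{th:ohm}}\label{sec:ohm}

By \eqref{eq:apriori} we have $\sup_{s\le n+1}|V_s|=O(\sqrt n)$. Hence $v_\pm$ can be computed along integer times. The same lemma gives $v_+\le A$, and \eqref{eq:work} with $\psi=0$ gives $v_-\ge0$.

Let $w\in[0,A]$ be the essential supremum of $v_+$. We fix a number $a>w$ and set
\[
\Lambda_n:=\Lambda(n,an).
\]
Almost surely $\sup_{s\le n}|X_s|<an$ for all large $n$, so Remark \ref{rem:lines} applies to $\Lambda_n$.

\smallskip

$\bullet$ {\bf Upper bound.} Let $\sigma_{n,y}(z):=\sgn(z(n)-y)\one_{\Lambda_n}(z)$. Atoms do not cross the tracer, and finitely many of them start in $[0,1]$. Therefore
\begin{equation}\label{eq:number}
\Pi_n(\sigma_{n,X_n})=\Pi_0(\sgn x;\Lambda_n)+O(1)=o(n),
\end{equation}
where the last equality follows from \eqref{eq:lln} and symmetry. A line with velocity $v$ belongs to $\Lambda_n$ if and only if $z(n)\in[-an-v^-n,\,an+v^+n]$, where $v^\pm=\max\{\pm v,0\}$. Thus
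\begin{equation}\label{eq:sides}
\nu(\sigma_{n,y}=\pm1)=(a+\kappa)n\mp y\qquad\text{for }|y|\le an .
\end{equation}
We apply \eqref{eq:work} with $\psi_{n,y}=F\sigma_{n,y}$ and get
\[
(2\sinh F-F)\,X_n\le2(a+\kappa)(\cosh F-1)\,n+o(n).
\]
Comparing power series, we see that $2(\cosh F-1)\le F(2\sinh F-F)$. Hence $v_+\le(a+\kappa)F$ a.s. Letting $a\downarrow w$ we obtain $w\le(w+\kappa)F$. This is the upper bound in \eqref{eq:ohm}.

\smallskip

$\bullet$ {\bf Lower bound.} The momentum balance and \eqref{eq:lln} give
\[
\Pi_n(v;\Lambda_n)=\Pi_0(v;\Lambda_n)+Fn-M(V_n-V_0)=Fn+o(n).
\]
Let $\theta\in(0,1]$ and apply \eqref{eq:work} with $\psi=\theta v\one_{\Lambda_n}$. Using \eqref{eq:box} we find that a.s.
\begin{equation}\label{eq:momentum}
\begin{split}
Fv_-&\ge\theta F-\int(2a+|v|)\big(\cosh(\theta v)-1\big)h(v)\,dv\\
&\ge\theta F-(a+2\kappa)\theta^2-C(1+a)\theta^4 .
\end{split}
\end{equation}
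With $a=A+1$ and $\theta$ small enough in terms of $F$, the right-hand side is positive. This proves Item (1).

If $F\le1/2$, then $w\le2\kappa F<F$ and we may take $a=F$. The choice $\theta=F/(4\kappa)$ in \eqref{eq:momentum} gives $v_-\ge F/(8\kappa)-CF^2$. Since $1/(8\kappa)=\pi\kappa/4$, Item (2) follows.
\qed

\section{Proof of Theorem \ref{th:einstein}}\label{sec:einstein}

From now on $M=1$ and $F\le F_0$, where $F_0\le1/2$ is a sufficiently small absolute constant. We keep the choice $a=F$, so that $\Lambda_n=\Lambda(n,Fn)$ and a.s.
\begin{equation}\label{eq:confined}
\sup_{s\le n}|X_s|<Fn\qquad\text{for all large }n .
\end{equation}
For equal masses a collision exchanges the two velocities. This provides a balance law for every function of the velocity, and hence the following bound.

\begin{Lemma}\label{lem:balance}
Let $\varphi:\bbR\to\bbR$ be odd, continuous and piecewise $C^1$, with $|\varphi(v)|\le1+v^2/2$. Then a.s.
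\begin{equation}\label{eq:balance}
\int_0^n\varphi'(V_s)\,ds\le\frac{X_n}F+\frac n2\int(2F+|v|)\,\varphi(v)^2e^{F|\varphi(v)|}h(v)\,dv+o(n).
\end{equation}
In particular, a.s.
\begin{equation}\label{eq:length}
\limsup_{n\to\infty}\frac1n\int_0^n|V_s|\,ds\le C .
\end{equation}
\end{Lemma}

\begin{proof}
Consider the sum of $\varphi$ over the velocities of the tracer and of the atoms in $\Lambda_n$. For large $n$ it is unchanged by all collisions in $[0,n]$, and between collisions its derivative is $F\varphi'(V_s)$. Since $\varphi$ is odd, $\nu(\varphi;\Lambda_n)=0$, and by \eqref{eq:lln} the initial value of the sum is $o(n)$. Therefore
\[
\Pi_n(\varphi;\Lambda_n)+\varphi(V_n)=F\int_0^n\varphi'(V_s)\,ds+o(n).
\]
We apply \eqref{eq:work} with $\psi=F\varphi\one_{\Lambda_n}$. Since $F\varphi(V_n)\le1+V_n^2/4$ and $\nu(\psi)=0$, we get
\[
F^2\int_0^n\varphi'(V_s)\,ds\le\nu(e^\psi-1-\psi)+FX_n+o(n).
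\]
Now \eqref{eq:balance} follows from $e^\psi-1-\psi\le\psi^2e^{|\psi|}/2$ and \eqref{eq:box}. To get \eqref{eq:length}, take $\varphi(v)=v|v|/2$ and use \eqref{eq:confined} and $F\le1/2$.
\end{proof}

We will apply \eqref{eq:balance} to an approximation of the sign function. For this we need to bound from below the time during which the tracer is slow. We fix the parameters
\begin{equation}\label{eq:parameters}
\e:=F^{1/13},\qquad\ell:=\e^{-4},\qquad T:=\e^{-6},\qquad\delta:=F^{1/40},
\end{equation}
and write $|I|$ for the Lebesgue measure of a set $I\subset\bbR$.

\begin{Definition}
A time $s$ is \emph{flat} if $s\ge T$ and $|X_s-X_r|\le2\e(s-r)$ for all $r\in[0,s-T]$.
\end{Definition}

This condition involves the whole past of the tracer. It ensures that only slow atoms can return at time $s$ after a free flight longer than $T$. The next two results are proved in Sections \ref{sec:flat} and \ref{sec:velocity}.

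\begin{Proposition}\label{prop:flat}
Almost surely,
\[
\limsup_{n\to\infty}\frac1n\big|\{s\in[0,n]:s\text{ is not flat}\}\big|\le C\e\sqrt{|\log\e|}.
\]
\end{Proposition}

\begin{Proposition}\label{prop:velocity}
Almost surely,
\[
\limsup_{n\to\infty}\frac1n\big|\{s\in[0,n]:s\text{ is flat and }|V_s|>\delta\}\big|\le2H(\delta)+C\e .
\]
\end{Proposition}

We can now conclude. Since $1-2H(\delta)\ge2\kappa\delta-\delta^3$, the two propositions give
\[
\liminf_{n\to\infty}\frac1{\delta n}\big|\{s\in[0,n]:|V_s|\le\delta\}\big|\ge2\kappa-\delta^2-\frac{C\e\sqrt{|\log\e|}}\delta\ge2\kappa-CF^{1/20}.
\]
In the last step we used that $\frac1{13}-\frac1{40}>\frac1{20}$. Take $\varphi(v):=\max\{-1,\min\{v/\delta,1\}\}$ in Lemma \ref{lem:balance}. Then $\varphi'(V_s)=\delta^{-1}\one_{\{|V_s|\le\delta\}}$ for almost every $s$, because $V$ is piecewise linear with slope $F$. The middle term on the right-hand side of \eqref{eq:balance} is at most $n(F+\kappa)e^F\le n(\kappa+CF)$. Therefore
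\[
\frac{v_-}F\ge2\kappa-CF^{1/20}-\kappa-CF\qquad\text{a.s.}
\]
This is the lower bound in \eqref{eq:einstein}, and the upper bound is contained in \eqref{eq:ohm}. Finally, for $t\ge1$ the ratio $|X_t|/t$ is dominated by the integrable variable $K+A$. Thus \eqref{eq:mean} follows from \eqref{eq:einstein} and the reverse Fatou lemma.
\qed

\section{Proof of Proposition \ref{prop:flat}}\label{sec:flat}

We first prove a law of large numbers for the number of lines crossing a family of segments. It holds uniformly over the family, for both $\Pi_0$ and $\Pi_n$.

We call \emph{chain} a sequence $S$ of $k\le n/\ell$ space-time segments with disjoint interiors, ordered in time, which lie on the graph of a common $\e$-Lipschitz function from $[0,n]$ to $[-n,n]$. We let $\cU_\pm(S)$ be the set of lines with $\pm v>\e$ which cross a segment of $S$ at an interior point. Note that
\[
\nu(\cU_\pm(S))\le n\int_\e^\infty(v+\e)h(v)\,dv\le n .
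\]

\begin{Lemma}\label{lem:chains}
Let $\gamma:=\sqrt{(\log\ell)/\ell}$. Almost surely, for all large $n$, all chains $S$, both signs and both $t\in\{0,n\}$,
\[
\big|\Pi_t(\cU_\pm(S))-\nu(\cU_\pm(S))\big|\le C\gamma n .
\]
\end{Lemma}

\begin{proof}
To each endpoint $(s,y)$ of a segment we attach the square $(\lfloor s\rfloor,\lfloor y\rfloor)+[0,1]^2$. The resulting list of $2k$ squares is called the \emph{type} of the chain.

Let us count the types with a given $k$. The integer times are non-decreasing, so they can be chosen in at most $\binom{n+2k}{2k}$ ways. The absolute increments of the integer heights have sum at most $\e n+2k\le n$, so the heights can be chosen in at most $(2n+1)2^{2k}\binom{n+2k}{2k}$ ways. We now use $\binom pj\le(ep/j)^j$ and sum over $k\le n/\ell$. For large $n$ there are at most $e^{C_1\gamma^2n}$ types, with $C_1$ an absolute constant.

For each type we fix a representative $S^0$, and let $B$ be the set of lines which meet one of its squares. The lines meeting a unit square have measure $1+2\kappa<2$, so $\nu(B)\le4n/\ell\le n$. A line outside $B$ leaves each square strictly on one side. Hence, for every chain $S$ of this type,
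\begin{equation}\label{eq:bracket}
\cU_\pm(S^0)\setminus B\ \subset\ \cU_\pm(S)\ \subset\ \cU_\pm(S^0)\cup B .
\end{equation}

Set $\lambda:=\gamma\sqrt{5(C_1+2)}$, which is at most $1$ if $F_0$ is small. Let $\cB_n$ be the set of configurations $\Pi$ such that $|\Pi(U)-\nu(U)|>\lambda n$ for one of the four sets $U=\cU_\pm(S^0)\setminus B$ or $U=\cU_\pm(S^0)\cup B$, for some type. By \eqref{eq:bernstein},
\[
\bbP(\Pi_0\in\cB_n)\le8e^{-2\gamma^2n}.
\]
Proposition \ref{prop:change} with $\Phi(y,V,\Pi)=\one_{\{|y|\le Fn\}}\one_{\cB_n}(\Pi)$ then gives
\[
\bbP\big(|X_n|\le Fn,\ \Pi_n\in\cB_n\big)\le16Fn\,e^{(F^2-2\gamma^2)n}.
\]
Both bounds are summable in $n$, since $\gamma\ge F$. By \eqref{eq:confined} and the Borel--Cantelli lemma, neither $\Pi_0$ nor $\Pi_n$ belongs to $\cB_n$ when $n$ is large. In that case \eqref{eq:bracket} bounds the deviation for every chain by $\lambda n+4n/\ell\le C\gamma n$.
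\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Take $n$ so large that \eqref{eq:confined} and the conclusion of Lemma \ref{lem:chains} hold, and that $\int_0^n|V_s|ds\le Cn$ (see \eqref{eq:length}). We introduce the lower envelope of the trajectory and its contact set:
\[
Z(s):=\min_{r\in[0,n]}\big(X_r+\e|s-r|\big),\qquad\cC:=\{s\in[0,n]:Z(s)=X_s\}.
\]
On $[0,n]$ the function $Z$ is $\e$-Lipschitz, takes values in $[-n,n]$ and satisfies $Z\le X$.

\smallskip

$\bullet$ {\bf Shape of the envelope.} If $r$ attains the minimum defining $Z(s)$, then $Z(r)\ge Z(s)-\e|s-r|=X_r$, so $r\in\cC$. The minimum can therefore be restricted to $\cC$. Since $X$ is $\e$-Lipschitz on $\cC$, it can be further restricted to the nearest points of $\cC$ to the left and to the right of $s$. Hence the closure of each component of $[0,n]\setminus\cC$ splits into at most two intervals $[s_0,s_1]$, which we call \emph{sides}, of the following kinds:
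\begin{itemize}
\item[-] \emph{rising}: $s_0\in\cC$ and $Z$ has constant slope $\e$ on $[s_0,s_1]$;
\item[-] \emph{falling}: $s_1\in\cC$ and $Z$ has constant slope $-\e$ on $[s_0,s_1]$.
\end{itemize}
A time at distance greater than $\ell$ from $\cC$ lies in a side of length greater than $\ell$.

\smallskip

$\bullet$ {\bf Rising sides.} Let $[s_0,s_1]$ be a rising side and let $U_\pm$ be the set of lines with $\pm v>\e$ which cross the graph of $Z$ at a time in $(s_0,s_1)$. We claim that
\begin{equation}\label{eq:rising}
\Pi_n(U_-)\le\Pi_0(U_+)+1 .
\end{equation}
Consider an atom whose line at time $n$ belongs to $U_-$, with crossing time $s$. This line is strictly below $Z$ on $(s,n]$. By Remark \ref{rem:lines}, the atom has no collision in $(s,n]$. Hence it is at $Z(s)$ at time $s$, and it lies to the left of the tracer. At time $s_0$ its position is thus at most $X_{s_0}=Z(s_0)$. Equality can hold for at most one atom, which we discard.

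Let $s'\in(s_0,s]$ be the first time after $s_0$ at which the atom reaches the graph of $Z$. On $[s_0,s')$ it has no collision, and so it follows a line $z'$, whose velocity must exceed $\e$. Then $z'<Z\le X$ on the whole of $[0,s')$. By Remark \ref{rem:lines} again, the atom has not collided before $s'$. Therefore its initial line is $z'$, which belongs to $U_+$. This proves \eqref{eq:rising}.

The parts of the graph of $Z$ over the rising sides of length greater than $\ell$ form a chain $S$. Let $L$ be the total length of these sides. A line with $|v|>\e$ meets the graph of $Z$ at most once. We can therefore sum \eqref{eq:rising} and get $\Pi_n(\cU_-(S))\le\Pi_0(\cU_+(S))+n/\ell$. On the other hand,
\[
\nu(\cU_-(S))-\nu(\cU_+(S))=L\int_\e^\infty\big[(v+\e)-(v-\e)\big]h(v)\,dv=2\e H(\e)L\ge\frac{\e L}2 .
\]
Lemma \ref{lem:chains} now implies that $L\le C\gamma n/\e$.

\smallskip

$\bullet$ {\bf Falling sides.} For a falling side the roles of the times $0$ and $n$ are exchanged. An atom whose initial line belongs to $U_+$ reaches the graph of $Z$ from the left without previous collisions. With at most one exception, it is strictly below $Z(s_1)=X_{s_1}$ at time $s_1$. After its last visit to the graph before $s_1$ it follows a line with $v<-\e$, which stays strictly below $Z$ up to time $n$. Hence its line at time $n$ belongs to $U_-$, and
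\[
\Pi_0(U_+)\le\Pi_n(U_-)+1 .
\]
Here $\nu(U_+)-\nu(U_-)=2\e H(\e)(s_1-s_0)$. As above, the falling sides of length greater than $\ell$ have total length at most $C\gamma n/\e$.

\smallskip

$\bullet$ {\bf Conclusion.} If $s$ is within distance $\ell$ of $\cC$, then
\[
X_s-Z(s)\le\e\ell+\int_{[s-\ell,s+\ell]\cap[0,n]}|V_r|\,dr .
\]
The integral of the right-hand side over $s\in[0,n]$ is at most $C\ell n$. By Markov's inequality and the bounds on the long sides,
\[
\big|\{s\in[0,n]:X_s-Z(s)>\e T\}\big|\le C\Big(\frac\gamma\e+\frac\ell{\e T}\Big)n\le C\e\sqrt{|\log\e|}\;n .
\]
If $s$ is outside this set and $0\le r\le s-T$, then
\[
X_s\le Z(s)+\e T\le X_r+\e(s-r)+\e T\le X_r+2\e(s-r).
\]
The counting arguments above did not use the direction of the force, and the conclusion of Lemma \ref{lem:chains} is invariant under reflection of space. We may thus repeat them for the upper envelope $\max_{r\in[0,n]}(X_r-\e|s-r|)$. This gives $X_s\ge X_r-2\e(s-r)$ for all $r\in[0,s-T]$, outside a set of times $s$ satisfying the same bound.
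\end{proof}

\section{Proof of Proposition \ref{prop:velocity}}\label{sec:velocity}

Let $\cF_u$ be the $\sigma$-algebra generated by $(X_r,V_r)_{r\le u}$, and let $E_s$ be the event that $s$ is flat and $|V_s|>\delta$. The main step is the following estimate.

\begin{Lemma}\label{lem:conditional}
For every $s\ge T$, a.s.
\[
\bbP(E_s\,|\,\cF_{s-T})\le p_*:=\frac{H(\delta-FT)}{H(2\e)}+FT^2 .
\]
\end{Lemma}

\begin{proof}
Set $u:=s-T$ and $b:=FT^2/2$. We may assume that there is no collision at time $u$ or at time $s$. Let $W\ge0$ be a bounded measurable functional of $(X_r,V_r)_{r\le u}$, and define the possibly empty interval
\[
G:=\{y\in\bbR:\ |y-X_r|\le2\e(s-r)\text{ for all }r\in[0,u]\}.
\]
The time $s$ is flat if and only if $X_s\in G$. We will use two elementary facts.
\begin{itemize}
\item[(a)] Let $b'\ge0$ and let $z=(x,v)$ be a line with $z(s)$ within distance $b'$ of $G$ and $|v|>2\e+b'/T$. Then $z$ misses $\Gamma_u$. On $[0,u]$ it lies to the left of the tracer if $v>0$, and to the right if $v<0$.
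\item[(b)] Adding to $\Pi_0$, or removing from it, a line which misses $\Gamma_u$ does not affect the motion of the other particles up to time $u$. In particular it does not affect $G$ or $W$.
\end{itemize}
To check (a), write $z(r)-X_r=(z(s)-X_r)-v(s-r)$ and note that $|z(s)-X_r|\le(2\e+b'/T)(s-r)$ for $r\in[0,u]$.

\smallskip

$\bullet$ {\bf Pulses and ranks.} From time $u$ on, we exchange the labels of the two particles at each collision. We obtain $C^1$ trajectories $p_j(r)$, $r\ge u$, which we call \emph{pulses} and which cross each other. The tracer moves along one pulse at a time. That pulse has acceleration $F$, and the others move freely. Setting $y_j:=p_j(u)+Tp_j'(u)$, we have
\begin{equation}\label{eq:pulses}
y_j\le p_j(s)\le y_j+b,\qquad|p_j'(s)-p_j'(u)|\le FT .
\end{equation}
Let $\cR:=\{j:p_j(u)>X_u\}$. For a family of points $\xi=(\xi_j)$ we define
\[
N_\xi(y):=\#\{j\in\cR:\xi_j<y\}-\#\{j\notin\cR:\xi_j\ge y\}.
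\]
Both terms are finite for $\xi=(y_j)$ and for $\xi=p(r):=(p_j(r))$, because finitely many initial lines meet any bounded region. At all times $r\ge u$ without collisions,
\begin{equation}\label{eq:rank}
N_{p(r)}(X_r)=-1 .
\end{equation}
Indeed, this is clear at $r=u$. A collision with an atom on the right does not change the set of pulses lying strictly to the left of the tracer. A collision with an atom on the left removes one pulse from this set and adds another one.

We write $N$ for $N_\xi$ with $\xi=(y_j)$. It is a non-decreasing, integer-valued step function, determined by the state at time $u$, and each $j$ contributes a unit jump just after $y_j$. We put $k_+:=0$ and $k_-:=-1$, and define
\[
I_\pm:=\{y:\ N(y-)\le k_\pm\le N(y+)\},\qquad J:=|G\cap I_+|+|G\cap I_-| .
\]
The set $I_\pm$ is a closed interval, which differs from $\{N=k_\pm\}$ by at most two points. For $z\in\Pi_0$ we denote by $G^z$, $N^z$, $I^z_\pm$, $W^z$ the corresponding objects for the system started from $\Pi_0\setminus\{z\}$.

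\smallskip

$\bullet$ {\bf A bound on $J$.} We call $z=(x,v)\in\Pi_0$ \emph{selected} if, for one of the two signs,
\[
\pm v>2\e,\qquad z(s)\in G^z,\qquad N^z(z(s))=k_\pm .
\]
Let $z$ be selected. By (a) and (b) we have $W^z=W$, and in the full system $z$ gives a pulse $j$ with $y_j=z(s)$. Moreover $j\notin\cR$ if $v>0$ and $j\in\cR$ if $v<0$. This pulse contributes $-1$ to $N(z(s))$ in the first case and $0$ in the second. In both cases $N(z(s))=-1$.

If $z$ and $\tilde z$ were both selected with $z(s)<\tilde z(s)$, we would have $N(\tilde z(s))\ge N(z(s))+1$, which is impossible. Distinct lines of $\Pi_0$ a.s.\ have distinct values at time $s$. Hence at most one line is selected. We apply the Mecke formula \eqref{eq:mecke} in the coordinates $(z(s),v)$ and get
\begin{equation}\label{eq:normalization}
H(2\e)\,\bbE[WJ]=\bbE\Big[\sum_{z\text{ selected}}W^z\Big]\le\bbE[W].
\end{equation}

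\smallskip

$\bullet$ {\bf The pulse carrying the tracer.} Suppose that $E_s$ occurs. Let $j$ be the pulse with $p_j(s)=X_s$, and let $z=(x,v)$ be the tangent line to $p_j$ at time $u$. By \eqref{eq:pulses} and \eqref{eq:parameters},
\[
z(s)=y_j\in[X_s-b,X_s],\qquad|v|>\delta-FT>2\e+b/T .
\]
Since $X_s\in G$, fact (a) shows that $z$ misses $\Gamma_u$. Thus at time $u$ the pulse $j$ is an atom, and by Remark \ref{rem:lines} this atom has not yet collided. Hence $z\in\Pi_0$. By (b), $G^z=G$ and $W^z=W$, and $N^z$ is obtained from $N$ by omitting the contribution of $j$.

Let $\pm$ be the sign of $v$. The contribution of $j$ to $N_{p(s)}(X_s)$ is $-1$ if $v>0$ and $0$ if $v<0$. By \eqref{eq:rank}, the other pulses contribute $k_\pm$. Applying \eqref{eq:pulses} to these other pulses we get
\[
N^z(X_s-b)\le k_\pm\le N^z(X_s).
\]
Hence the interval $[X_s-b,X_s]$ meets $I^z_\pm$. It also meets $G^z$, and it contains $z(s)$.

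We have shown that on $E_s$ there are a sign and a line $z\in\Pi_0$ such that $\pm v>\delta-FT$, $W^z=W$, and $z(s)$ is within distance $b$ of both $G^z$ and $I_\pm^z$. The set of points within distance $b$ of each of two intervals has measure at most $2b$ plus the measure of their intersection. A second application of \eqref{eq:mecke} therefore gives
\[
\bbE[W\one_{E_s}]\le H(\delta-FT)\,\bbE\big[W(J+4b)\big].
\]
By \eqref{eq:normalization}, and since $H(\delta-FT)\le1/2$, the right-hand side is at most $p_*\bbE[W]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:velocity}]
For $k\ge1$ let $Y_k:=\int_{kT}^{(k+1)T}\one_{E_s}\,ds$. The variable $Y_k$ is $\cF_{(k+1)T}$-measurable and takes values in $[0,T]$. By Lemma \ref{lem:conditional} and Fubini's theorem,
\[
\bbE[Y_k\,|\,\cF_{(k-1)T}]\le p_*T .
\]
Along even $k$, and along odd $k$, the variables $Y_k-\bbE[Y_k\,|\,\cF_{(k-1)T}]$ are bounded martingale differences. The strong law of large numbers for martingales gives
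\[
\limsup_{n\to\infty}\frac1n\int_0^n\one_{E_s}\,ds\le p_*\qquad\text{a.s.}
\]
By \eqref{eq:parameters} we have $FT\le FT^2=\e$. As $H$ is Lipschitz and $H(0)=1/2$, it follows that $p_*\le2H(\delta)+C\e$.
\end{proof}

\section{Proof of Theorem \ref{th:wake}}\label{sec:wake}

By Theorem \ref{th:einstein}, the inequality \eqref{eq:work} is almost an equality for the test function $F\sigma_{n,y}$ of Section \ref{sec:ohm}. We obtain the response of the gas by perturbing this function.

Set $g_n(z):=g(z(n)/n,v)$ and $\bar g_n:=g_n\one_{\Lambda_n}$, so that $G_n=\Pi_n(g_n)-\nu(g_n)$. For large $n$, the configurations $\Pi_n$ and $\Pi_0$ agree outside $\Lambda_n$. Hence \eqref{eq:lln} gives
\[
G_n=\Pi_n(\bar g_n)-\nu(\bar g_n)+o(n).
\]
Let $\eta\in[-1,1]$ and $\psi_{n,y}:=F(\sigma_{n,y}+\eta\bar g_n)$. We abbreviate $\psi:=\psi_{n,X_n}$ and $Q_n:=\nu(\sigma_{n,X_n}\bar g_n)$. By \eqref{eq:number} and \eqref{eq:sides},
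\[
\Pi_n(\psi)-\nu(\psi)=2FX_n+F\eta G_n+o(n).
\]
Since $|\psi|\le2F\one_{\Lambda_n}$ and $\nu(\Lambda_n)=2(F+\kappa)n$, a Taylor expansion gives
\[
\nu(e^\psi-1-\psi)\le\kappa F^2n+F^2\eta Q_n+CF^2(F+\eta^2)n .
\]
We insert these two relations in \eqref{eq:work} and divide by $F^2n$:
\[
\eta\Big(\frac{G_n}{Fn}-\frac{Q_n}n\Big)\le\kappa-\frac{X_n}{Fn}+C(F+\eta^2)+o(1).
\]
By \eqref{eq:einstein}, the right-hand side is at most $C(F^{1/20}+\eta^2)+o(1)$. Taking $\eta=\pm F^{1/40}$ we get
\[
\limsup_{n\to\infty}\Big|\frac{G_n}{Fn}-\frac{Q_n}n\Big|\le CF^{1/40}\qquad\text{a.s.}
\]
Finally,
\[
\frac{Q_n}n=\int_\bbR h(v)\int_{-F-v^-}^{F+v^+}\sgn\Big(y-\frac{X_n}n\Big)g(y,v)\,dy\,dv .
\]
When $|X_n|\le Fn$, this differs from $\int h(v)\int_0^vg(y,v)\,dy\,dv$ by at most $4F$.
\qed

\appendix

\section{Dynamics of finitely many particles}\label{app}

We prove Lemma \ref{lem:finite} by the usual flux argument for hard core systems (cf.\ \cite{MPPP}). We call a collision \emph{regular} if it involves one atom and the relative velocity is non-zero.

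The motion between collisions preserves Lebesgue measure on $\bbR^{2N+2}$. The collision rule is a linear involution of $(V,v)$ which changes the sign of $v-V$. It therefore preserves the flux measure on the hyperplane $\{q_i=X\}$, whose density is proportional to $|v_i-V|$. Consequently the flow preserves Lebesgue measure along trajectories with finitely many collisions, all regular. It is injective on these trajectories, since it can be run backwards. The balance laws hold because collisions conserve momentum and kinetic energy. By the energy balance, trajectories issued from a bounded set $B$ remain in a bounded set $B'$ up to time $t$, as long as they are defined.

A regular collision at time $s\le t$, preceded by finitely many regular ones, determines the initial datum through $s$ and the incoming state. This correspondence locally maps the product of $ds$ and of the flux measure to Lebesgue measure. Hence the integral over $B$ of the number of such collisions is at most $t$ times the total flux through the collision hyperplanes in $B'$, which is finite. Thus, for almost every initial datum, regular collisions do not accumulate.

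The states at which a non-regular collision occurs lie in finitely many subspaces of codimension two. The initial data which reach them after finitely many regular collisions lie in a countable union of smooth images of subsets of $\bbR^{2N+1}$. They form a null set.
\qed

\end{document}
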